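\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Concentration of mass of holomorphic cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hecke cusp form of weight $k$ and level one, scaled so that $F=y^{k/2}f$ has $L^2$-norm $1$. We show that $\|F\|_4^4\leq k^{1/6+\eps}$ for all but $O(\log\log K)$ of the forms of weight $k\leq K$. This halves the exponent of Blomer, Khan and Young. For every form without exception we obtain the exponent $0.3063$. Both proofs rest on a positivity principle that compares Hecke operators of weight $k$ with those of weight $0$.
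\end{abstract}

\maketitle

\section{Introduction}

Let $B_k$ be a basis of Hecke eigenforms for the space $S_k$ of cusp forms of even weight $k$ for $\Gamma=SL_2(\mathbb{Z})$. To $f\in B_k$ we attach $F(z)=y^{k/2}f(z)$, whose modulus is a function on $X=\Gamma\backslash\mathbb{H}$, and we scale $f$ so that $\|F\|_2=1$ with respect to $dx\,dy/y^2$. The fourth moment of $F$ measures how much of this mass can sit on a small set. Xia's bound \cite{X}
\begin{equation}\label{sup}
\|F\|_\infty\ll k^{1/4+\eps}
\end{equation}
gives $\|F\|_4^4\ll k^{1/2+\eps}$. Blomer, Khan and Young \cite[Theorem 1.1]{BKY} proved
\begin{equation}\label{bky}
\|F\|_4^4\ll k^{1/3+\eps}
\end{equation}
and conjectured that $\|F\|_4^4$ tends to $6/\pi$. As far as we know, \eqref{bky} is still the best published bound for an individual form. Our first result replaces it by its square root, apart from an extremely thin set of possible exceptions.

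\begin{theorem}\label{thm1}
Let $\eps>0$ and $K\geq 3$. The inequality
\[
\|F\|_4^4\leq k^{1/6+\eps}
\]
holds for all but $O_\eps(\log\log K)$ of the eigenforms $f$ of weight $k\leq K$.
\end{theorem}

There are $\asymp K^2$ eigenforms of weight at most $K$. In particular, for all but $O_\eps(\log\log K)$ weights $k\leq K$ the bound holds for \emph{every} $f\in B_k$. For the same forms, interpolation with \eqref{sup} gives
\[
\|F\|_p\ll\begin{cases} k^{\frac1{12}-\frac1{6p}+\eps}, & 2\leq p\leq 4,\\ k^{\frac14-\frac5{6p}+\eps}, & 4\leq p<\infty.\end{cases}
\]
Our second result improves \eqref{bky} with no exceptions at all.

\begin{theorem}\label{thm2}
For every $f\in B_k$ we have
\[
\|F\|_4^4\ll_\eps k^{\alpha+\eps},\qquad \alpha=\frac{\sqrt{65}-5}{10}=0.30622\ldots.
\]
\end{theorem}

Work on this problem since \cite{BKY} has been conditional or on average. Zenz \cite{Ze} showed $\|F\|_4\ll 1$ under the generalized Riemann hypothesis. Khan \cite{Kh} confirmed the conjecture on average over $f$ and $k$, and Liu \cite{Liu} shortened the average over $k$. Khayutin and Steiner \cite{KS} obtained an essentially sharp upper bound on average over $B_k$. These averages leave room for about $k^{5/6}$ forms of each weight to violate the inequality of Theorem \ref{thm1}. For Hecke-Maa{\ss} forms, Humphries and Khan \cite{HK} obtained a strong bound by spectral reciprocity, and Ki \cite{Ki} proved the essentially optimal one. Ki's argument exploits the oscillation of the $K$-Bessel function, which has no counterpart in the Fourier expansion of $f$.

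Theorem \ref{thm1} comes from an inequality that is valid for all forms. Let $\lambda_f(n)$ be the Hecke eigenvalues of $f$, normalized so that Deligne's bound reads $|\lambda_f(n)|\leq\tau(n)$, and put
\[
\delta_f=\min_{1\leq L\leq k}\frac1L\sum_{\ell\leq L}\lambda_f(\ell)^2\in(0,1].
\]

\begin{theorem}\label{thm3}
For every $f\in B_k$ we have
\[
\|F\|_4^4\ll_\eps \delta_f^{-4}\,k^{1/6+\eps}.
\]
\end{theorem}

One expects $\delta_f\gg k^{-\eps}$ for all $f$. We prove this for all but $O_\eps(\log\log K)$ forms of weight at most $K$, in the spirit of Linnik's theorem on the least quadratic non-residue \cite{Li} and its automorphic analogue by Duke and Kowalski \cite{DK}. We cannot rule out the remaining forms, which would have abnormally small eigenvalues at most small primes. The same difficulty limits the amplifier in the sup-norm problem \cite{IS}. We also do not reach the expected bound $k^\eps$. The exponent $1/6$ comes from the Weyl bound for $L$-functions of Maa{\ss} forms and for the zeta function, and the Lindel\"of hypothesis for these would replace it by $0$.

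As in \cite[Corollary 1.5]{BKY}, bounds for the fourth moment give subconvexity for triple products in which all three forms vary.

\begin{corollary}\label{cor}
Let $f\in B_k$, $h\in B_l$ and $g\in B_{k+l}$. Then
\[
L(1/2,f\times g\times h)\ll_\eps (k+l)^{1+\eps}(kl)^{\alpha/2}.
\]
If $f$ and $h$ satisfy the inequality of Theorem \ref{thm1}, then $\alpha/2$ can be replaced by $1/12$.
\end{corollary}

The exponent $1/12$ beats the convexity bound $((k+l)kl)^{1/2}$ for $k^{1/5+\delta}\leq l\leq k^{5-\delta}$. The range in \cite{BKY} is $k^{1/2+\delta}\leq l\leq k^{2-\delta}$.

The proof of \eqref{bky} expands $F^2$ into eigenforms $g$ of weight $2k$ and applies the Weyl bound to $L(1/2,g)$, which has conductor $k^2$. Expanding $|F|^2$ into Maa{\ss} forms brings in $L$-functions of conductor only $k$. But, as explained in \cite[Section 1]{BKY}, it also leaves a harder mean value of $L$-functions of degree $6$. We profit from the smaller conductor without meeting this mean value. Let $\Phi$ be the restriction of $F$ to the set where $|F|$ is large. Amplification bounds the mass of $\Phi$ by a combination of matrix coefficients of Hecke operators $T_r$, with coefficients over whose signs we have no control. Each matrix coefficient is at most the corresponding one for the weight $0$ function $|\Phi|$, and these are non-negative. We may therefore replace the unknown coefficients by a smooth weight. The sum over $r$ then produces the standard $L$-functions of Maa{\ss} forms with spectral parameter up to about $\sqrt k$. Triple product $L$-functions play no role in the proofs of Theorems \ref{thm1} and \ref{thm3}.

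For Theorem \ref{thm2} we return to the expansion of $F^2$ and amplify the forms $g$ instead of $f$. The argument for \eqref{bky} is sharp only if $F^2$ is close to a combination of very few $g$. The same positivity principle, together with Ki's theorem and the spectral large sieve, shows that this cannot happen when $\|F\|_4$ is large. Exceptional $g$ are removed by an iteration through the weights $2k,4k,8k,\ldots$.

Amplification was introduced into the study of eigenfunctions by Iwaniec and Sarnak \cite{IS}. Bourgain and Lindenstrauss \cite{BL} used Hecke operators to bound the mass of small sets, and Hou and Huang \cite{HH} give a recent application of amplification to $L^p$-norms. Replacing coefficients by a smooth majorant, and raising to a power before applying a mean value theorem, are familiar devices in the theory of Dirichlet polynomials; see for instance \cite{HB}.

Throughout, $\eps$ is an arbitrarily small positive number that need not be the same at each occurrence. Implied constants may depend on $\eps$ and on the parameter $\eta$ introduced in Subsection \ref{regular}, and weights are assumed large in terms of both.

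\section{Spectral and period formulae}\label{sec2}

This section collects our tools. In Subsection \ref{regular} we reduce Theorem \ref{thm1} to Theorem \ref{thm3} and a counting result, and in Subsection \ref{watson} we deduce Corollary \ref{cor}.

\subsection{Hecke operators and the Bergman kernel}
Let $L^2(X,k)$ be the space of functions on $\mathbb{H}$ that satisfy $\Phi(\gamma z)=(j(\gamma,z)/|j(\gamma,z)|)^k\Phi(z)$ for $\gamma\in\Gamma$ and are square-integrable on $X$. In every even weight, including $0$, the Hecke operators are given by
\[
T_n\Phi(z)=\frac1{\sqrt n}\sum_{ad=n}\ \sum_{b\,(\mathrm{mod}\,d)}\Phi\Bigl(\frac{az+b}{d}\Bigr).
\]
They are bounded and self-adjoint, $T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}$, and $T_nF=\lambda_f(n)F$. They commute with the orthogonal projection $\Pi_k$ of $L^2(X,k)$ onto $y^{k/2}S_k$, which is given by the Bergman kernel (see \cite{Za}):
\[
\Pi_k\Phi(z)=\frac{k-1}{4\pi}\int_{\mathbb{H}}\Bigl(\frac{2i\sqrt{yy'}}{z-\bar{z}'}\Bigr)^k\Phi(z')\,\frac{dx'dy'}{y'^2}.
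\]
Let $J_k$ be the operator on $L^2(X)$ obtained by replacing this kernel by its absolute value. By the triangle inequality,
\begin{equation}\label{pos}
|\langle T_r\Pi_k\Phi,\Phi\rangle|\leq\langle T_rJ_k|\Phi|,|\Phi|\rangle ,
\end{equation}
and the same holds with a product of Hecke operators in place of $T_r$.

The kernel of $J_k$ is a point-pair invariant. Hence $J_k$ multiplies a Laplace eigenfunction of eigenvalue $1/4+t^2$ by a number $h_k(t)$. Applying $J_k$ to $y^{1/2+it}$ and evaluating two beta integrals, we find
\[
h_k(t)=(k-1)\,\frac{\Gamma(\frac{k-1}2+it)\Gamma(\frac{k-1}2-it)}{\Gamma(k/2)^2}.
\]
In particular $0<h_k(0)\leq h_k(i/2)\leq3$. For real $t$ and fixed $A>0$, the product formula for the gamma function gives
\begin{equation}\label{hbound}
\begin{split}
0<h_k(t)&=h_k(0)\prod_{n\geq0}\Bigl(1+\frac{t^2}{(\frac{k-1}2+n)^2}\Bigr)^{-1}\\
&\leq3\Bigl(1+\frac{t^2}{4k^2}\Bigr)^{-k}\ll_A\Bigl(1+\frac{t^2}{k}\Bigr)^{-A}.
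\end{split}
\end{equation}

\subsection{The spectral decomposition}
Let $u_j$ run through an orthonormal basis of Hecke-Maa{\ss} cusp forms for $\Gamma$. Their spectral parameters $t_j$ are real and greater than $1$. Let $E_t=E(\cdot,1/2+it)$ be the Eisenstein series, with Hecke eigenvalues $\sum_{ab=r}(a/b)^{it}$. We write $u$ for either $u_j$ or $E_t$, with spectral parameter $t_u$ and real Hecke eigenvalues $\lambda_u(r)$, and we put
\[
\int\mathcal{F}(u)\,du=\sum_j\mathcal{F}(u_j)+\frac1{4\pi}\int_{-\infty}^\infty\mathcal{F}(E_t)\,dt.
\]
Let $\phi\geq0$ be a bounded function on $X$ that decays rapidly in the cusp. By the spectral theorem \cite[Chapter 7]{Iw} we have $\int|\langle\phi,u\rangle|^2du\leq\|\phi\|_2^2$ and
\begin{equation}\label{spec}
\langle T_rJ_k\phi,\phi\rangle=\frac3\pi h_k(i/2)\frac{\sigma(r)}{\sqrt r}\|\phi\|_1^2+\int\lambda_u(r)h_k(t_u)|\langle\phi,u\rangle|^2du,
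\end{equation}
where $\sigma(r)$ is the sum of the divisors of $r$. The analogous formula holds for products of Hecke operators.

We will need the Weyl bounds
\begin{equation}\label{weyl}
L(1/2+i\tau,u_j)\ll(t_j+|\tau|)^{1/3+\eps},\qquad \zeta(1/2+i\tau)\ll(1+|\tau|)^{1/6+\eps},
\end{equation}
the first of which is due to Jutila and Motohashi \cite{JM}.

\subsection{The cusp}
For $z\in X$ let $\hgt(z)$ be the imaginary part of its representative in the standard fundamental domain. The Fourier expansion of the Eisenstein series gives the crude bound
\begin{equation}\label{eis}
E_t(z)\ll(1+|t|)\,\hgt(z)^{1/2}.
\end{equation}

\begin{lemma}\label{cusp}
For $f\in B_k$ we have $\int_X|F|^2\,\hgt\ll k^\eps$.
\end{lemma}

\begin{proof}
By \cite[(2.1)]{BKY} and the bound $L(1,\sym^2f)\gg k^{-\eps}$ of \cite{HL},
\[
f(z)=a_f\sum_{n\geq1}\lambda_f(n)(4\pi n)^{(k-1)/2}e(nz),\qquad|a_f|^2=\frac{2\pi^2}{\Gamma(k)L(1,\sym^2f)}\ll\frac{k^\eps}{\Gamma(k)}.
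\]
Enlarging the fundamental domain to $|x|\leq1/2$, $y\geq1/2$, we bound the integral by
\[
|a_f|^2\sum_{n\geq1}\frac{\lambda_f(n)^2}{4\pi n}\int_{2\pi n}^\infty v^{k-1}e^{-v}dv\ll k^\eps\sum_{n\geq1}\frac{\tau(n)^2}{n}\min\Bigl(1,\frac kn\Bigr)\ll k^\eps.\qedhere
\]
\end{proof}

\subsection{Regular forms}\label{regular}
Fix $0<\eta<1/100$. We call $f\in B_k$ \emph{regular} if
\[
\sum_{k^{\eta/2}<p\leq k^\eta}\frac{\lambda_f(p)^2}{p}\geq\frac14,
\]
and \emph{lacunary} otherwise. The expected value of this sum is $\log2$. The following result is proved in Section \ref{sec5}.

\begin{proposition}\label{count}
There is a constant $E=E(\eta)\geq1$ such that, for every $K\geq2$, at most $E$ lacunary forms have weight in $[K,K^{5/4}]$.
\end{proposition}

\begin{lemma}\label{amp}
Let $f\in B_k$ be regular. Then there is a power of two $P$ with
\begin{equation}\label{goodP}
\tfrac12k^{\eta/2}\leq P\leq k^\eta,\qquad\sum_{P<p\leq2P}\lambda_f(p)^2\gg\frac{P}{\log k}.
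\end{equation}
Moreover $\delta_f\gg k^{-2\eta}$.
\end{lemma}

\begin{proof}
The first claim follows by a dyadic subdivision. Call the sum in \eqref{goodP} $\Sigma$. Given $1\leq L\leq k$, let $n\geq0$ be the largest integer with $(2P)^n\leq L$, so that $n\leq2/\eta$. We keep only those $\ell$ that are products of $n$ distinct primes in $(P,2P]$. Since $\lambda_f(p)^2\leq4$,
\[
\sum_{\ell\leq L}\lambda_f(\ell)^2\geq\frac1{n!}\prod_{0\leq i<n}(\Sigma-4i)\gg\frac{P^n}{(\log k)^n}\gg Lk^{-2\eta}.\qedhere
\]
\end{proof}

Theorem \ref{thm3} and Lemma \ref{amp} give $\|F\|_4^4\ll k^{1/6+9\eta}$ for all regular $f$. The interval $[2,K]$ is covered by $O(\log\log K)$ intervals $[K',K'^{5/4}]$, so Proposition \ref{count} shows that there are $O(\log\log K)$ lacunary forms of weight at most $K$. Taking $\eta\leq\eps/10$, we obtain Theorem \ref{thm1}.

\subsection{Watson's formula}\label{watson}
Let $f\in B_k$, $h\in B_l$, $g\in B_{k+l}$, with associated functions $F,H,G$. Watson's formula \cite{Wa}, in the form \cite[(2.6)]{BKY}, states that
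\begin{equation}\label{wat}
|\langle FH,G\rangle|^2=\frac{\pi^3}{2(k+l-1)}\cdot\frac{L(1/2,f\times g\times h)}{L(1,\sym^2f)L(1,\sym^2g)L(1,\sym^2h)}.
\end{equation}
The left side is at most $\|F\|_4^2\|H\|_4^2$, and the $L$-values in the denominator are $O((k+l)^\eps)$. Thus Corollary \ref{cor} follows from Theorems \ref{thm1} and \ref{thm2}.

For $h=f$ the triple product factors, and \eqref{wat} becomes $|\langle F^2,G\rangle|^2=a_gb_g$ with
\[
a_g=\frac{\pi^3}{2(2k-1)}\cdot\frac{L(1/2,\sym^2f\times g)}{L(1,\sym^2f)^2L(1,\sym^2g)},\qquad b_g=L(1/2,g).
\]
Both numbers are non-negative \cite{La,KZ}, and
\begin{equation}\label{moments}
\sum_{g\in B_{2k}}a_g\ll k^\eps,\qquad\sum_{g\in B_{2k}}b_g^3\ll k^{1+\eps}.
\end{equation}
The first bound is \cite[Theorem 1.4]{BKY} combined with \cite{HL}. The second is due to Peng \cite[Theorem 3.1.1]{Pe}; see also \cite{Yo}. We use \eqref{moments} only in Section \ref{sec4}.

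\section{A mean value of matrix coefficients}\label{sec3}

In this section we prove Theorem \ref{thm3}. The key estimate concerns an arbitrary function of weight $k$, and it allows absolute values inside the sum.

\begin{proposition}\label{key}
Let $\Phi\in L^2(X,k)$ be bounded and compactly supported on $X$, and let $R\geq1$. Then
\[
\sum_{r\leq R}|\langle T_r\Pi_k\Phi,\Phi\rangle|\ll R^{3/2}\|\Phi\|_1^2+R^{1+\eps}\|\hgt^{1/2}\Phi\|_1^2+R^{1/2}k^{1/6+\eps}\|\Phi\|_2^2.
\]
\end{proposition}

\begin{proof}
Put $\phi=|\Phi|$. Fix a smooth function $w\geq0$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The right side of \eqref{pos} is non-negative for every $r$. By \eqref{pos} and \eqref{spec}, our sum is therefore at most
\begin{equation}\label{smooth}
\sum_rw(r/R)\langle T_rJ_k\phi,\phi\rangle=O(R^{3/2}\|\phi\|_1^2)+\int W(u)h_k(t_u)|\langle\phi,u\rangle|^2du,
\end{equation}
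where
\[
W(u)=\sum_rw(r/R)\lambda_u(r)=\frac1{2\pi i}\int_{(2)}\tilde w(s)R^sL(s,u)\,ds .
\]
Here $L(s,E_t)=\zeta(s+it)\zeta(s-it)$, and the Mellin transform $\tilde w$ is holomorphic in $\Re s>0$ and decays rapidly in vertical strips.

We move the contour to $\Re s=1/2$. For cusp forms, \eqref{weyl} gives $W(u_j)\ll R^{1/2}t_j^{1/3+\eps}$. For $E_t$ with $|t|\geq1$ we also pick up the residues $\tilde w(1\pm it)R^{1\pm it}\zeta(1\pm2it)$, and for $|t|<1$ we estimate the sum trivially. In both cases
\[
W(E_t)\ll R^{1/2}(1+|t|)^{1/3+\eps}+R^{1+\eps}(1+|t|)^{-4}.
\]
By \eqref{hbound} we have $h_k(t)(1+|t|)^{1/3+\eps}\ll k^{1/6+\eps}$. So the terms with $R^{1/2}$ contribute $O(R^{1/2}k^{1/6+\eps}\|\phi\|_2^2)$ to \eqref{smooth}. By \eqref{eis}, the remaining term contributes
\[
\ll R^{1+\eps}\int_{-\infty}^\infty(1+|t|)^{-2}\,dt\;\|\hgt^{1/2}\phi\|_1^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
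Let $1\leq\Lambda\leq\|F\|_\infty^2$. Let $\Phi$ be equal to $F$ where $|F|^2>\Lambda$ and to $0$ elsewhere, and put
\[
m=m(\Lambda)=\|\Phi\|_2^2=\langle\Phi,F\rangle\leq1.
\]
We have $|\Phi|\leq|\Phi|^2/\sqrt\Lambda$. Together with Cauchy--Schwarz and Lemma \ref{cusp}, this gives
\begin{equation}\label{norms}
\|\Phi\|_1^2\leq\frac{m^2}{\Lambda},\qquad\|\hgt^{1/2}\Phi\|_1^2\leq\frac m\Lambda\int_X|F|^2\,\hgt\ll\frac{k^\eps m}{\Lambda}.
\end{equation}

For $1\leq L\leq k$ consider the self-adjoint operator $A=\sum_{\ell\leq L}\lambda_f(\ell)T_\ell$. It has $F$ as an eigenfunction with eigenvalue at least $\delta_fL$. Since $\Pi_kF=F$ and $\|F\|_2=1$,
\[
(\delta_fLm)^2\leq|\langle A\Pi_k\Phi,F\rangle|^2\leq\|A\Pi_k\Phi\|_2^2=\langle A^2\Pi_k\Phi,\Phi\rangle.
\]
By the Hecke relations,
\[
A^2=\sum_{d\leq L}\ \sum_{a,b\leq L/d}\lambda_f(da)\lambda_f(db)T_{ab}.
\]
Deligne's bound and the divisor bound now give
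\[
(\delta_fLm)^2\ll k^\eps\sum_{d\leq L}\ \sum_{r\leq(L/d)^2}|\langle T_r\Pi_k\Phi,\Phi\rangle|.
\]
We insert Proposition \ref{key} and \eqref{norms} and sum over $d$. For some constant $C=C(\eps)\geq1$ we obtain
\begin{equation}\label{main}
\delta_f^2L^2m^2\leq Ck^\eps\Bigl(\frac{L^3m^2}{\Lambda}+\frac{L^2m}{\Lambda}+Lk^{1/6}m\Bigr).
\end{equation}

Choose $L=\delta_f^2\Lambda/(2Ck^\eps)$, which is at most $k$ by \eqref{sup}. If $L\geq1$, the first term on the right of \eqref{main} is half of the left side, and hence
\[
m\ll\frac{k^\eps}{\delta_f^2}\Bigl(\frac1\Lambda+\frac{k^{1/6}}{L}\Bigr)\ll\frac{k^{1/6+2\eps}}{\delta_f^4\Lambda}.
\]
If $L<1$, the final bound follows from $m\leq1$. Integrating over $\Lambda$, we conclude that
\[
\|F\|_4^4\leq1+\int_{1\leq\Lambda\leq\|F\|_\infty^2}m(\Lambda)\,d\Lambda\ll\delta_f^{-4}k^{1/6+2\eps}\log k.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

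For $f\in B_k$ and $g\in B_{2k}$ we write
\[
\rho=|F|^2,\qquad M=M_f=\|F\|_4^4,\qquad c_g=|\langle F^2,G\rangle|^2=a_gb_g.
\]
Then $M=\sum_{g\in B_{2k}}c_g$. We have $1\ll M\ll k^{1/3+\eps}$ by Cauchy--Schwarz and \eqref{bky}, and H\"older's inequality gives
\begin{equation}\label{43}
\|\rho\|_{4/3}\leq\|\rho\|_1^{1/2}\|\rho\|_2^{1/2}=M^{1/4}.
\end{equation}
The next proposition says that the numbers $c_g$ cannot be concentrated on very few regular forms. The trivial bound for its left side is $M^2$.

\begin{proposition}\label{spread}
For $0\leq\theta\leq1$ we have
\[
\sum_{\substack{g\in B_{2k}\\ g\text{ regular}}}c_g^2\ll k^{2\eta}\bigl(k^\theta+M^{2-\theta/2}\bigr).
\]
\end{proposition}

We first show how this implies Theorem \ref{thm2}. Let $M'$ be the sum of $c_g$ over the regular $g\in B_{2k}$. We apply H\"older's inequality to $c_g=a_g^{3/5}(b_g^3)^{1/5}(c_g^2)^{1/5}$. By \eqref{moments} and Proposition \ref{spread},
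\[
M'^5\ll k^{1+3\eta}\bigl(k^\theta+M^{2-\theta/2}\bigr).
\]
We take $\theta=(\sqrt{65}-7)/2$, for which $(1+\theta)/5=1/(3+\theta/2)=\alpha$. If $M\leq2M'$, it follows that
\begin{equation}\label{alt1}
M_f\ll k^{\alpha+\eta}.
\end{equation}
If $M>2M'$, then by Proposition \ref{count} some lacunary $g\in B_{2k}$ has $c_g\geq M_f/(2E)$. On the other hand $c_g\leq\|\rho\|_{4/3}^2\|G\|_4^2\leq(M_fM_g)^{1/2}$ by \eqref{43}. Hence
\begin{equation}\label{alt2}
M_g\geq M_f/(4E^2)\quad\text{for some lacunary }g\in B_{2k}.
\end{equation}

Starting from $f_0=f$, we apply this alternative repeatedly. Whenever \eqref{alt2} applies to $f_i\in B_{2^ik}$, we call the resulting lacunary form $f_{i+1}$. Since $2^{E+1}k\leq k^{5/4}$, Proposition \ref{count} shows that $f_1,\ldots,f_{E+1}$ cannot all exist. So \eqref{alt1} applies to some $f_i$ with $i\leq E$, and
\[
M_f\leq(4E^2)^iM_{f_i}\ll k^{\alpha+\eta}.
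\]
As $\eta$ is arbitrary, this proves Theorem \ref{thm2}.

For the proof of Proposition \ref{spread} we quote three results. The first two are the $L^4$-bounds
\begin{equation}\label{l4}
\|u_j\|_4\ll t_j^\eps,\qquad\|E_t^*\|_4\ll(1+|t|)^\eps\quad(|t|\geq1),
\end{equation}
where $E_t^*$ is obtained from $E_t$ by removing the constant term where $\hgt(z)>2$. The bound for cusp forms is Ki's theorem \cite[Theorem 1]{Ki}. The bound for Eisenstein series is due to Spinu \cite{Sp}; see also Humphries \cite{Hu}. The third is the spectral large sieve inequality
\begin{equation}\label{ls}
\int_{1\leq|t_u|\leq U}\Bigl|\sum_{r\leq Y}x_r\lambda_u(r)\Bigr|^2du\ll(UY)^\eps(U^2+Y)\sum_{r\leq Y}|x_r|^2
\end{equation}
for $U,Y\geq1$ and complex $x_r$. This is \cite[Theorem 2]{DI}, with the harmonic weights removed by means of \cite[Theorem 8.3]{Iw} and the bound $\zeta(1+2it)\ll\log(2+|t|)$ for $|t|\geq1$.

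\begin{proof}[Proof of Proposition \ref{spread}]
Every regular $g\in B_{2k}$ satisfies \eqref{goodP}, with $2k$ in place of $k$, for one of $O(\log k)$ values of $P$. We fix $P$, and let $\mathcal{G}$ be the set of regular $g$ that satisfy \eqref{goodP} for this $P$. Let $\PP$ be the set of primes in $(P,2P]$. For two eigenforms $v,v'$ of any type put
\[
\gamma(v,v')=\frac1{|\PP|}\sum_{p\in\PP}\lambda_v(p)\lambda_{v'}(p)\in\mathbb{R}.
\]
Then $\gamma(g,g)\gg1$ for $g\in\mathcal{G}$. Let $n$ be the largest even integer with $P^n\leq k^\theta$, and let $N$ be the least even integer with $P^N\geq k$. Since $\frac12k^{\eta/2}\leq P\leq k^{2\eta}$, we have
\begin{equation}\label{nN}
0\leq n\leq N\ll1,\qquad n/N\geq\theta-8\eta.
\end{equation}

\emph{Step 1: passage to weight $0$.} For $\mathbf{p}=(p_1,\ldots,p_n)\in\PP^n$ write $T_{\mathbf p}=T_{p_1}\cdots T_{p_n}$. Then $\langle T_{\mathbf p}F^2,F^2\rangle=\sum_gc_g\lambda_g(p_1)\cdots\lambda_g(p_n)$. As $n$ is even,
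\begin{equation}\label{lower}
\frac1{|\PP|^n}\sum_{\mathbf p\in\PP^n}|\langle T_{\mathbf p}F^2,F^2\rangle|^2=\sum_{g,g'\in B_{2k}}c_gc_{g'}\gamma(g,g')^n\gg\sum_{g\in\mathcal{G}}c_g^2.
\end{equation}
Since $\Pi_{2k}F^2=F^2$, we have $|\langle T_{\mathbf p}F^2,F^2\rangle|\leq\langle T_{\mathbf p}J_{2k}\rho,\rho\rangle$ by \eqref{pos}. We expand this as in \eqref{spec} and set $U=k^{1/2+\eps}$. The constant function contributes $O(P^{n/2})$. So does the spectrum with $|t_u|>U$, by \eqref{hbound} and the trivial bound $|\lambda_u(p)|\leq2\sqrt p$. The Eisenstein series with $|t|<1$ contribute $O(k^\eps)$, by \eqref{eis} and Lemma \ref{cusp}.

For the rest, put $\omega(u)=h_{2k}(t_u)|\langle\rho,u\rangle|^2$ if $1\leq|t_u|\leq U$, and $\omega(u)=0$ otherwise. Let $\lambda_u^*$ be the completely multiplicative function that agrees with $\lambda_u$ on primes. Define
\[
\beta(r)=\int\lambda_u^*(r)\omega(u)\,du
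\]
and, for integers $i\geq0$,
\[
Q_i=\frac1{|\PP|^i}\sum_{\mathbf p\in\PP^i}\beta(p_1\cdots p_i)^2=\iint\gamma(u,u')^i\omega(u)\omega(u')\,du\,du'.
\]
We have shown that $\langle T_{\mathbf p}F^2,F^2\rangle\ll k^\eps P^{n/2}+|\beta(p_1\cdots p_n)|$. Thus \eqref{lower} gives
\begin{equation}\label{step1}
\sum_{g\in\mathcal{G}}c_g^2\ll k^{\theta+\eps}+Q_n.
\end{equation}

\emph{Step 2: raising to a power.} By \eqref{43} and \eqref{l4} we have $\langle\rho,u\rangle\ll k^\eps M^{1/4}$ on the support of $\omega$. Here the constant term of $E_t$, which is $O(\hgt^{1/2})$, is handled by Lemma \ref{cusp}. Hence
\begin{equation}\label{omega}
\int\omega(u)\,du\ll M,\qquad\int\omega(u)^2du\ll k^\eps M^{3/2}.
\end{equation}
Define $q\geq0$ by $Q_N=M^2q^N$. Since $N$ is even, H\"older's inequality gives
\begin{equation}\label{holder}
Q_i\leq Q_0^{1-i/N}Q_N^{i/N}\ll M^2q^i\qquad(0\leq i\leq N).
\end{equation}

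\emph{Step 3: the large sieve.} The Hecke relations express $\lambda_u(p^e)$ as a fixed monic polynomial of degree $e$ in $\lambda_u(p)$, involving only exponents of the same parity as $e$. So if $r$ is a product of $N$ primes from $\PP$, then
\[
\beta(r)^2\ll\Bigl|\int\lambda_u(r)\omega(u)\,du\Bigr|^2+\sum_{\substack{d^2\mid r\\d>1}}\beta(r/d^2)^2.
\]
We sum this over $r$. A product of $i$ primes from $\PP$ arises from at least one and at most $i!$ tuples in $\PP^i$. Sorting the terms by the number of prime factors of $d$, we get
\[
Q_N\ll\frac1{|\PP|^N}\sum_{r\leq(2P)^N}\Bigl|\int\lambda_u(r)\omega(u)\,du\Bigr|^2+\sum_{i=1}^{N/2}\frac{Q_{N-2i}}{|\PP|^i}.
\]
We have $U^2\leq k^\eps P^N$ and $|\PP|^N\gg k^{-\eps}P^N$. By the dual form of \eqref{ls} and by \eqref{omega}, the first term is therefore $O(k^\eps M^{3/2})$. With \eqref{holder} this yields
\[
q^N\ll k^\eps M^{-1/2}+q^N\sum_{i=1}^{N/2}(q^2|\PP|)^{-i},
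\]
where we may assume $q>0$. If $q^2|\PP|$ exceeds a large constant, the last term can be absorbed into the left side. Otherwise $q^N\ll|\PP|^{-N/2}\ll k^{-1/2+\eps}\ll M^{-1/2}$. In either case $q^N\ll k^\eps M^{-1/2}$. Now \eqref{holder} and \eqref{nN} give
\[
Q_n\ll k^\eps M^{2-n/(2N)}\ll k^{4\eta/3+\eps}M^{2-\theta/2}.
\]
We insert this into \eqref{step1} and sum over $P$ to complete the proof.
\end{proof}

\section{A sieve bound for lacunary forms}\label{sec5}

It remains to prove Proposition \ref{count}. The argument follows the pattern of \cite{DK}. Because we need a bound that is free of logarithms, we insert smooth sieve weights of the kind used in \cite[Appendix D]{GT}.

We may assume that $K$ is large. Let $\mathcal{E}$ be the set of lacunary forms of weight in $[K,K^{5/4}]$. Put $z=K^{5\eta/8}$, and let $\PP$ now denote the set of primes in $(z,K^\eta]$. For each weight $k$ under consideration, $\PP$ is contained in $(k^{\eta/2},k^\eta]$. We have $\sum_{p\in\PP}1/p=\log(8/5)+o(1)>0.46$ and $\lambda_f(p^2)=\lambda_f(p)^2-1$. Hence
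\[
\sum_{p\in\PP}\frac{\lambda_f(p^2)}{p}\leq-\frac15\qquad(f\in\mathcal{E}).
\]
Let $n$ be an even integer, large in terms of $\eta$, and let $\mathcal{M}$ be the set of products of $n$ distinct primes from $\PP$. Since $|\lambda_f(p^2)|\leq3$, each $f\in\mathcal{E}$ satisfies
\[
\sum_{m\in\mathcal{M}}\frac{\lambda_f(m^2)}{m}=\frac1{n!}\Bigl(\sum_{p\in\PP}\frac{\lambda_f(p^2)}{p}\Bigr)^n+O(1/z)\gg1.
\]
Summing over $f$ and applying Cauchy--Schwarz, we obtain
\begin{equation}\label{cs}
|\mathcal{E}|^2\ll\sum_{m\in\mathcal{M}}\frac1m\Bigl(\sum_{f\in\mathcal{E}}\lambda_f(m^2)\Bigr)^2.
\end{equation}

Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$. Put $Y_1=z^n/2$ and $Y_2=K^{\eta n}$, and define
\[
w(m)=\Bigl(\sum_{d\mid m}\mu(d)\chi\Bigl(\frac{\log d}{\log z}\Bigr)\Bigr)^2,\qquad V(m)=e^{-m/Y_2}-e^{-m/Y_1}.
\]
Both functions are non-negative, and on $\mathcal{M}$ we have $w(m)=1$ and $V(m)\geq e^{-1}-e^{-2}$. So \eqref{cs} implies
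\begin{equation}\label{gram}
|\mathcal{E}|^2\ll\sum_{f,f'\in\mathcal{E}}D(f,f'),\qquad D(f,f')=\sum_{m\geq1}\frac{\mu(m)^2w(m)V(m)}{m}\lambda_f(m^2)\lambda_{f'}(m^2).
\end{equation}

\begin{lemma}\label{diag}
For $f,f'\in\mathcal{E}$ we have $D(f,f)\ll1$, and $D(f,f')\ll1/K$ if $f\neq f'$.
\end{lemma}

With this lemma, \eqref{gram} gives $|\mathcal{E}|^2\ll|\mathcal{E}|+|\mathcal{E}|^2/K$. Hence $|\mathcal{E}|\ll1$, which is Proposition \ref{count}.

\begin{proof}[Proof of Lemma \ref{diag}]
Write $e^x\chi(x)=\int\psi(\xi)e^{-i\xi x}d\xi$ with a Schwartz function $\psi$. Then
\[
\sum_{d\mid m}\mu(d)\chi\Bigl(\frac{\log d}{\log z}\Bigr)=\int\psi(\xi)\prod_{p\mid m}\bigl(1-p^{-(1+i\xi)/\log z}\bigr)d\xi,
\]
and by Cauchy--Schwarz
\[
w(m)\ll\int|\psi(\xi)|\prod_{p\mid m}\min\Bigl(2,\frac{(1+|\xi|)\log p}{\log z}\Bigr)^2d\xi.
\]
We also have $V(m)\ll m^{-1/\log Y_2}$. With Deligne's bound it follows that
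\[
D(f,f)\ll\int|\psi(\xi)|\exp\Bigl(\sum_p\frac{9}{p^{1+1/\log Y_2}}\min\Bigl(2,\frac{(1+|\xi|)\log p}{\log z}\Bigr)^2\Bigr)d\xi.
\]
By Mertens' estimates, the primes $p\leq z^{1/(1+|\xi|)}$ contribute $O(1)$ to the inner sum. Since $\log Y_2\asymp\log z$, the larger primes contribute at most $36\log(1+|\xi|)+O(1)$. Thus $D(f,f)\ll\int|\psi(\xi)|(1+|\xi|)^{36}d\xi\ll1$.

Now let $f\neq f'$. The lifts $\sym^2f$ and $\sym^2f'$ are self-dual and cuspidal \cite{GJ}. They are distinct by Ramakrishnan's appendix to \cite{DK}, because two different eigenforms of level one are not twists of each other. Therefore $L(s)=L(s,\sym^2f\times\sym^2f')$ is entire. The convexity bound gives $L(s)\ll(K(1+|\Im s|))^C$ for $\Re s\geq3/4$, with an absolute constant $C$; see \cite[Chapter 5]{IK}. For squarefree $d$, a comparison of Euler products using Deligne's bound shows that
\[
\sum_{m\equiv0\,(\mathrm{mod}\,d)}\frac{\mu(m)^2\lambda_f(m^2)\lambda_{f'}(m^2)}{m^s}=L(s)H_d(s),
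\]
where $H_d$ is holomorphic in $\Re s>1/2$ and bounded in $\Re s\geq3/4$, uniformly in $d$, $f$ and $f'$. Opening the square in $w(m)$, we express $D(f,f')$ as a sum of $O(z^2)$ bounded multiples of integrals
\[
\frac1{2\pi i}\int_{(1)}L(1+s)H_d(1+s)\Gamma(s)(Y_2^s-Y_1^s)\,ds.
\]
The integrand is regular at $s=0$, so we can move the contour to $\Re s=-1/4$. This gives $D(f,f')\ll z^2K^CY_1^{-1/4}$, which is $O(1/K)$ once $n$ is large enough in terms of $\eta$.
\end{proof}

\end{document}
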